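\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Shrinking targets without mixing]{Shrinking targets without mixing and the logarithm law for polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the time which a geodesic on a flat surface with cone points needs to approach a finite set, with no assumption on mixing or on the cone angles. As an application we prove the logarithm law for the billiard in every polygon: for all but countably many target points, almost every trajectory approaches the target with the optimal exponent.
\end{abstract}

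\subjclass{37C83; 37A25; 37E35; 37D40}
\keywords{Logarithm laws; shrinking targets; polygonal billiards; flat surfaces; geodesic flow}
\maketitle

\section{Introduction}

Consider a flow $\Phi^t$ on a space $N$, preserving a probability measure $\mu$. The hitting time of a set $A\subset N$ is
\[
\tau(z,A)=\inf\{t\ge 0:\Phi^t z\in A\}.
\]
For a small target one expects $\tau(z,A)$ to be, on a logarithmic scale, the inverse of the flux through $A$. Since Sullivan's work on cusp excursions \cite{Su}, statements which confirm this are called logarithm laws. Let $\Phi^t$ be the geodesic flow of an $n$-manifold, and write $x_t$ for the base point of $\Phi^tz$. The flux through a ball of radius $r$ has order $r^{n-1}$, and the corresponding law is the following.

\begin{theorem}[Maucourant \cite{Mau}, Galatolo--Nisoli \cite{GN}]
Let $M$ be a smooth, closed, connected $n$-manifold of negative curvature. For every $p\in M$ and Liouville almost every $z$,
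\begin{equation}\label{law}
\limsup_{t\to\infty}\frac{-\log d(p,x_t)}{\log t}=\frac1{n-1}.
\end{equation}
\end{theorem}

Maucourant treated constant curvature. Galatolo and Nisoli reached variable curvature by showing that the law follows from superpolynomial decay of correlations. Qualitative information cannot replace this hypothesis, since there are smooth mixing flows for which logarithm laws fail \cite{GP}.

The other classical source of such laws is renormalization. It applies to translation surfaces, and hence to billiards in polygons whose angles are rational multiples of $\pi$. There a detailed theory is available, starting from \cite{KMS,Mas}; see \cite{Ch,CC,MTW,BC} for shrinking targets and related questions.

For the billiard in an irrational polygon neither approach is available. The entropy is zero \cite{Ka}, no rate of mixing is known, and there is no renormalization scheme. For a long time ergodicity was known only for a dense $G_\delta$ set of tables \cite{KMS} and for explicit tables with very well approximable angles \cite{Vo}. It has recently been proved, together with weak mixing, for all triangles with an irrational angle \cite{O1,O2}. This makes almost every trajectory dense, but it gives no rate. To our knowledge, for a general polygon it was not known that typical trajectories approach a given point at any power rate.

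In this paper we prove that \eqref{law} holds in this setting too. \emph{In every polygon, for all points $p$ outside a countable set, almost every billiard trajectory satisfies}
\[
\limsup_{t\to\infty}\frac{-\log d(p,x_t)}{\log t}=1 .
\]
\emph{At the remaining points the upper limit is still at least a positive constant.} There is no Diophantine or genericity condition on the table. The same holds for the geodesic flow of every closed oriented flat surface with cone points (Theorem \ref{main} and Corollary \ref{bill}).

The general tool is Theorem \ref{finite}. It says that a set of $k$ balls of radius $r$ is reached before time $r^{-1-\epsilon}$, except for a set of initial conditions whose measure is asymptotically $O((k\epsilon)^{-1/2})$. In its proof, decay of correlations is replaced by a comparison between energy and capacity. We build a function on the phase space which is close to $1$ over the targets and close to $0$ on the orbits that miss them. Its average over directions has Dirichlet energy $O(1/(\epsilon\log(1/r)))$, \emph{with a constant independent of $k$}. On the other hand, the capacity of the targets has order $k/\log(1/r)$. For large $k$ the function must therefore be close to $1$ on most of the phase space. A zero-one law, proved in Section \ref{inv}, then allows us to pass from $k$ targets to one.

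The energy identity we start from (Lemma \ref{energy}) is the flat case of an identity of Guillemin and Kazhdan \cite{GK}. Its iteration over Fourier modes is used by Paternain, Salo and Uhlmann \cite{PSU}, and Cauchy--Riemann operators were used on flat surfaces by Forni \cite{Fo} and by Forni and Moll \cite{FM}. We claim no novelty for this identity, for the zero-one law, or for the rational case of the main theorem. Two questions remain open. We do not know whether the countable exceptional set is empty. We also determine only the lower limit of $\log\tau/(-\log r)$ for a single ball, whereas in negative curvature the limit exists \cite{GN}.

\section{Hitting times, Dirichlet energy, finite targets}

By a \emph{flat surface} we mean a closed, connected, oriented surface $S$ of area $1$, with a nonempty finite set $\Sigma$ and a metric which is Euclidean on $S\setminus\Sigma$ and conical at the points of $\Sigma$. The angle $2\pi$ is allowed. We denote by $\alpha(p)$ the total angle at $p\in S$, and for a finite set $Z$ we put
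\[
\alpha(Z)=\sum_{p\in Z}\alpha(p),\qquad D=1+\alpha(\Sigma).
\]
Let $N$ be the unit tangent bundle of $S\setminus\Sigma$ and $d\mu=dA\,d\theta/2\pi$. The geodesic flow $\Phi^t$ is defined for all times on a set of full measure, and it preserves $\mu$. Our targets are the sets
\[
U_\rho(Z)=\{z\in N: d(x_0,Z)<\rho\}.
\]
An orbit which reaches $U_\rho(\{p\})$ by time $t$ spends a time at least $\rho$ within distance $2\rho$ of $p$ during $[0,t+\rho]$. Hence, with a constant depending only on $S$,
\begin{equation}\label{first}
\mu\{\tau(z,U_\rho(\{p\}))\le t\}\le C_S\,\rho\,(t+\rho).
\end{equation}
The next theorem is an estimate in the opposite direction.

\begin{theorem}\label{finite}
There is an absolute constant $C_0$ such that, for every flat surface $S$, every nonempty finite set $Z\subset S$ and every $\epsilon>0$,
\begin{equation}\label{fin}
\limsup_{\rho\to0}\ \mu\{\tau(z,U_\rho(Z))>\rho^{-1-\epsilon}\}\le C_0\sqrt{\frac{D}{\epsilon\,\alpha(Z)}} .
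\end{equation}
\end{theorem}

We first recall the energy identity. In an oriented Euclidean chart we write $z=(x,\theta)$. We let $\nabla$ be the gradient in $x$ at fixed $\theta$, and
\[
X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2 .
\]
A change of chart shifts $\theta$ by a constant. So $X$, $Y$ and $|\nabla w|$ are globally defined, and $X$ generates the flow. We expand functions on $N$ as
\[
w=\sum_{j\in\mathbb Z}\hat w_j(x)e^{ij\theta}.
\]
The average $\hat w_0$ is a function on $S\setminus\Sigma$. The other coefficients change from chart to chart by constant factors of modulus one. Let $\Pi_j$ be the fibrewise orthogonal projection onto the frequencies larger than $j$. We write $|w|_x$ for the norm in $L^2(d\theta/2\pi)$ on the fibre over $x$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu)$.

We call a bounded measurable function $w$ \emph{horizontally Lipschitz} if $x\mapsto w(x,\theta)$ is Lipschitz in convex charts, with a constant independent of $\theta$ and of the chart. We call it \emph{admissible} if it also vanishes over a neighbourhood of $\Sigma$.

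\begin{lemma}\label{energy}
If $w$ is admissible, then for every $j\in\mathbb Z$
\begin{equation}\label{GK}
\|\nabla\hat w_j\|^2\le 4\,|\langle\Pi_jXw,Yw\rangle| .
\end{equation}
If $F$ is admissible and $G$ is horizontally Lipschitz, then
\begin{equation}\label{two}
|\langle\Pi_jF,YG\rangle|\le\min\Big\{\int_S|F|_x\,|\nabla G|_x\,dA,\ \int_S|\nabla F|_x\,|G|_x\,dA\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\partial=(\partial_1-i\partial_2)/2$ and $\bar\partial=(\partial_1+i\partial_2)/2$. The one-form $\operatorname{Im}(\overline{\hat w_m}\,d\hat w_m)$ is globally defined and compactly supported in $S\setminus\Sigma$. Its differential is $2(|\partial\hat w_m|^2-|\bar\partial\hat w_m|^2)\,dA$. By Stokes' theorem,
\[
\|\partial\hat w_m\|^2=\|\bar\partial\hat w_m\|^2=e_m/4,\qquad\text{where } e_m=\|\nabla\hat w_m\|^2 .
\]
We have $X=e^{i\theta}\partial+e^{-i\theta}\bar\partial$ and $-iY=e^{i\theta}\partial-e^{-i\theta}\bar\partial$. So the $m$-th coefficients of $Xw$ and $-iYw$ are $\partial\hat w_{m-1}\pm\bar\partial\hat w_{m+1}$. The real part of their scalar product is $(e_{m-1}-e_{m+1})/4$. Since $\sum e_m=\|\nabla w\|^2<\infty$, summing over $m>j$ gives
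\[
\operatorname{Re}\langle\Pi_jXw,-iYw\rangle=(e_j+e_{j+1})/4,
\]
which implies \eqref{GK}.

The first bound in \eqref{two} is the Cauchy--Schwarz inequality on each fibre. For the second, note that $\Pi_jF$ vanishes near $\Sigma$ and that $Y$ preserves $\mu$. Thus $\langle\Pi_jF,YG\rangle=-\langle Y\Pi_jF,G\rangle$. In a chart $\Pi_j$ commutes with $\nabla$, so $|Y\Pi_jF|_x\le|\nabla F|_x$.
\end{proof}

We now construct the function to which the lemma will be applied. Fix $Z$ and $\epsilon$. For the rest of this section $\rho$ is small, depending on $S$, $Z$ and $\epsilon$, and $C$ denotes absolute constants. Put
\[
T=\rho^{-1-\epsilon},\qquad r=\frac{\rho}{\log^2(1/\rho)},\qquad a(x)=\frac1r\,e^{-d(x,Z)/r}.
\]
Then
\begin{equation}\label{a}
0<a\le\frac1r,\qquad|\nabla a|\le\frac ar,\qquad\int_Sa\,dA\le2\alpha(Z)\,r .
\end{equation}
We regard $a$ also as a function on $N$, and we write $\|w\|_a^2=\int a|w|^2d\mu$. Let $\mathcal H$ be the set of powers of $2$ in the interval $[1/T,\,r^{1+\epsilon/2}]$. Its cardinality $n$ satisfies
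\begin{equation}\label{n}
n\ge\frac\epsilon2\log\frac1r .
\end{equation}

For $s\le0\le t$ let
\[
y_z(s,t)=\min_{s\le t'\le t}d(x_{t'},\Sigma),\qquad I_z(s,t)=\int_s^ta(x_{t'})\,dt' .
\]
If the orbit runs into $\Sigma$ during $[s,t]$, we set $y_z(s,t)=0$. Let $\psi(y)$ be $0$ for $y\le1$, $y-1$ for $1\le y\le2$, and $1$ for $y\ge2$. For $h\in\mathcal H$ we define
\begin{align*}
v_h(z)&=\iint_{s\le0\le t,\ t-s\le T}\psi\Big(\frac{y_z(s,t)}h\Big)\,a(x_s)\,a(x_t)\,e^{-I_z(s,t)}\,ds\,dt,\\
V_h^+(z)&=\int_0^T\psi\Big(\frac{y_z(0,t)}h\Big)\,a(x_t)\,e^{-I_z(0,t)}\,dt,\\
V_h^-(z)&=\int_{-T}^0\psi\Big(\frac{y_z(s,0)}h\Big)\,a(x_s)\,e^{-I_z(s,0)}\,ds .
\end{align*}
The integrands are understood to be zero whenever the factor $\psi$ is zero. We also put $W_h=V_h^+-V_h^-$.

These formulas have a simple meaning. Place marks along the orbit according to a Poisson process of intensity $a(x_t)\,dt$, so that marks appear almost only near $Z$. Then $a(x_s)a(x_t)e^{-I_z(s,t)}$ is the joint density of the last mark $s$ before time $0$ and the first mark $t$ after it. Up to the smoothing by $\psi$, the number $v_h(z)$ is the probability that the segment between these marks has length at most $T$ and stays at distance $h$ from $\Sigma$. In particular $v_h$ and $V_h^\pm$ take values in $[0,1]$.

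\begin{lemma}\label{vh}
For $h\in\mathcal H$ the functions $v_h$ and $V_h^\pm$ are admissible, and
\begin{gather}
Xv_h=aW_h,\label{X}\\
\int a\,(1-v_h)\,d\mu+\|W_h\|_a^2\le CDh,\label{L2}\\
\|\nabla v_h\|_a^2+\|\nabla W_h\|_a^2\le CD/h .\label{H1}
\end{gather}
\end{lemma}

\begin{proof}
Fix an orbit which is defined for all times, and let $K(s,t)$ be the integrand in the definition of $v_h$, extended by the same formula to all $s\le t$. Then $v_h(\Phi^\xi z)$ is the integral of $K$ over $\{s\le\xi\le t,\ t-s\le T\}$. Differentiating in $\xi$ gives \eqref{X}.

Let $B$ be the closed $3h$-neighbourhood of $\Sigma$. Let $q^+(z)=e^{-I_z(0,t_B)}$, where $t_B\ge0$ is the first time at which $x_t\in B$, and let $q^+(z)=0$ if there is no such time. This is the probability that the orbit reaches $B$ before the first mark. Let $b^+(z)=e^{-I_z(0,T/2)}$ be the probability that there is no mark in $[0,T/2]$. Define $q^-$ and $b^-$ in the same way for negative times. We claim that
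\begin{equation}\label{kac}
\int a\,q^\pm\,d\mu\le CDh,\qquad\int a\,b^\pm\,d\mu\le\frac2T\le2h .
\end{equation}
By time reversal it is enough to consider the sign $+$.

The area of $B$ is at most $CDh^2$ and $a\le1/r\le 1/h$. So the vectors based in $B$ contribute at most $CDh$ to the first integral. Any other $z$ with $q^+(z)>0$ can be written uniquely as $\Phi^{-t}\zeta$, where $\zeta$ is the vector with which its orbit first enters $B$. In these coordinates $\mu$ is the product of $dt$ and the flux measure on the vectors entering $B$. The total flux is $\operatorname{length}(\partial B)/\pi=3h\alpha(\Sigma)/\pi$. For each $\zeta$,
\[
\int_0^\infty a(x_{-t})\,e^{-I_\zeta(-t,0)}\,dt\le1 .
\]
This proves the first estimate in \eqref{kac}. For the second, let $L=T/2$. By the invariance of $\mu$,
\[
\int a\,b^+d\mu=\frac1L\int\!\!\int_0^La(x_\xi)\,e^{-\int_\xi^{\xi+L}a}\,d\xi\,d\mu\le\frac1L\int\!\!\int_0^La(x_\xi)\,e^{-\int_\xi^{L}a}\,d\xi\,d\mu\le\frac1L ,
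\]
where the inner integrals of $a$ are taken along the orbit.

Each of $1-v_h$, $1-V_h^+$ and $1-V_h^-$ is almost everywhere at most $q^++q^-+b^++b^-$. Moreover $W_h^2\le|W_h|\le(1-V_h^+)+(1-V_h^-)$. So \eqref{L2} follows from \eqref{kac}.

It remains to estimate the gradients. Let $z'$ be obtained from $z$ by a parallel displacement of length $\delta$. If $y_z(s,t)>\delta$, the $\delta$-neighbourhood of the developed segment is isometrically immersed in $S\setminus\Sigma$. The orbit of $z'$ is then the image of the translated segment, and it stays within $\delta$ of the orbit of $z$ during $[s,t]$. It follows that $y_{z'}(s,t)\ge y_z(s,t)-\delta$, and this inequality is trivial if $y_z(s,t)\le\delta$. Thus $y_z(s,t)$ is $1$-Lipschitz in $x$ at fixed $\theta$.

Where $y_z(s,t)>0$, the same observation and \eqref{a} show that the density $m=a(x_s)a(x_t)e^{-I_z(s,t)}$ satisfies
\[
|\nabla m|\le\frac{2+I_z(s,t)}r\,m .
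\]
Taking $I_z(s,0)$ and $I_z(0,t)$ as variables, we get $\iint(2+I_z(s,t))\,m\,ds\,dt\le4$. The factor $\psi(y_z(s,t)/h)$ is $1/h$-Lipschitz. It vanishes where $y_z(s,t)\le h$, and it is locally constant unless the segment meets $B$. Therefore $v_h$ is horizontally Lipschitz, it vanishes over the $h$-neighbourhood of $\Sigma$, and almost everywhere
\[
|\nabla v_h|\le\frac4r+\frac{q^++q^-}h .
\]
The same argument applies to $V_h^\pm$. Since $0\le q^\pm\le1$, \eqref{a} and \eqref{kac} bound the left side of \eqref{H1} by $C\alpha(Z)/r+CD/h$. Finally $\alpha(Z)/r\le1/h$ for small $\rho$, because $h\le r^{1+\epsilon/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let
\[
v=\frac1n\sum_{h\in\mathcal H}v_h,\qquad\bar v=\int v\,d\mu .
\]
We first bound the energy of $\hat v_0$. Let $h,h'\in\mathcal H$, and apply \eqref{two} with $F=Xv_h=aW_h$ and $G=1-v_{h'}$. The first bound in \eqref{two} and Lemma \ref{vh} give
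\[
|\langle\Pi_0Xv_h,Yv_{h'}\rangle|\le\|W_h\|_a\,\|\nabla v_{h'}\|_a\le CD\sqrt{h/h'} .
\]
We have $|\nabla(aW_h)|\le a(|\nabla W_h|+|W_h|/r)$ and $h\le r$. So the second bound gives
\[
|\langle\Pi_0Xv_h,Yv_{h'}\rangle|\le\Big(\|\nabla W_h\|_a+\frac{\|W_h\|_a}r\Big)\|1-v_{h'}\|_a\le CD\sqrt{h'/h} .
\]
The smaller of the two estimates decays geometrically away from the diagonal $h=h'$. By \eqref{GK} and \eqref{n},
\begin{equation}\label{small}
\|\nabla\hat v_0\|^2\le\frac{CD}{n^2}\sum_{h,h'\in\mathcal H}\min\Big\{\frac h{h'},\frac{h'}h\Big\}^{1/2}\le\frac{CD}n\le\frac{CD}{\epsilon\log(1/r)} .
\end{equation}

We now compare this with the capacity of the targets. Fix $R>0$ so small that the closed balls of radius $R$ around the points of $Z$ are disjoint Euclidean discs or cones. For $p\in Z$ let $M_p(s)$ be the average of $\hat v_0$ on the circle of radius $s$ around $p$. The Cauchy--Schwarz inequality in polar coordinates gives, for $0<s<R$,
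\begin{equation}\label{cap}
\alpha(p)\,|M_p(s)-M_p(R)|^2\le\log\frac Rs\int_{B(p,R)}|\nabla\hat v_0|^2\,dA .
\end{equation}
By the trace and Poincar\'e inequalities on $S$, the difference $|M_p(R)-\bar v|$ is at most $\|\nabla\hat v_0\|$ times a constant independent of $\rho$. By \eqref{small} it tends to zero with $\rho$.

On $B(p,r)$ we have $a\ge1/(er)$. Hence \eqref{L2} gives
\[
\int_{B(p,r)}(1-\hat v_0)\,dA\le CD\,r^{2+\epsilon/2}.
\]
So we can choose $s_p\in[r/2,r]$ in such a way that $M_p(s_p)\to1$ as $\rho\to0$. We take $s=s_p$ in \eqref{cap}, sum over $p\in Z$, and use \eqref{small}. This yields
\begin{equation}\label{mean}
\limsup_{\rho\to0}\ \alpha(Z)\,(1-\bar v)^2\le\frac{CD}\epsilon .
\end{equation}

Finally, if $\tau(z,U_\rho(Z))>T$, then
\[
v(z)\le\int_0^Ta(x_t)\,dt\le\frac Tr\,e^{-\log^2(1/\rho)},
\]
and the right side tends to zero. Since $v\le1$, we get $\mu\{\tau(z,U_\rho(Z))>T\}\le1-\bar v+o(1)$. The theorem follows from \eqref{mean}.
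\end{proof}

\begin{remark}
The essential point is that $Z$ does not appear in \eqref{kac}. A passage near $\Sigma$ affects $v_h$ only as far as the nearest mark on each side, so it is counted a bounded number of times however many targets there are. The smooth intensity $a$ is needed for the same reason. A target with a sharp boundary would create discontinuities of its own, in number proportional to $\alpha(Z)$.
\end{remark}

\begin{remark}
For a single point, \eqref{fin} says that hitting times are polynomial with high probability. If $p\notin\Sigma$ and $K\ge2$, the ball of radius $\rho$ around $p$ is reached by time $\rho^{-K}$ outside a set of measure at most $C\sqrt{D/K}+o(1)$.
\end{remark}

\section{Invariant functions for flat geodesic flows}\label{inv}

To pass from positive measure to full measure we need to know the invariant sets. Recall that the \emph{holonomy} of $S$ is the group of rotations obtained by parallel transport along loops in $S\setminus\Sigma$. If it is trivial, $S$ is a \emph{translation surface}, and $\theta$ is globally defined.

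For translation surfaces the next statement follows from \cite{KMS}, and for doubles of irrational triangles it is the theorem of \cite{O1}. We need it for all flat surfaces, so we give a proof.

\begin{proposition}\label{erg}
Let $f$ be a bounded function on $N$ which is invariant under the flow. If the holonomy is infinite, then $f$ is constant almost everywhere. If the holonomy is trivial, then $f$ coincides almost everywhere with a function of $\theta$.
\end{proposition}

\begin{proof}
We may assume $|f|\le1$. Constants in this proof may depend on $S$. Fix $c\in(0,1)$. For small $h$ let
\[
\chi_h(z)=\min\Big\{1,\ \frac hc\,\inf\{|t|:d(x_t,\Sigma)\le3h\}\Big\}.
\]
The function $\chi_hf$ vanishes over the $3h$-neighbourhood of $\Sigma$. Since $f$ is invariant, $|X(\chi_hf)|\le h/c$. By \eqref{first}, $\mu\{\chi_h<1\}\le C(c+h^2)$.

Let $w_h$ be the convolution of $\chi_hf$, in the variable $x$, with a fixed smooth radial probability kernel rescaled to the disc of radius $h$. At points with $d(x,\Sigma)>h$ this is defined by the exponential map and parallel transport, and locally it is an ordinary convolution in the plane. It vanishes where $h<d(x,\Sigma)<2h$, and we extend it by zero. Then $w_h$ and $Xw_h$ are admissible, $|w_h|\le1$, and
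\[
|Xw_h|\le\frac hc,\qquad|\Delta Xw_h|\le\frac C{ch},\qquad\limsup_{h\to0}\|w_h-f\|_{L^1}\le Cc .
\]
Here $\Delta$ is the Laplacian in $x$. For $h'\le h$ an integration by parts gives
\[
|\langle\nabla Xw_h,\nabla Xw_{h'}\rangle|=|\langle\Delta Xw_h,Xw_{h'}\rangle|\le\frac C{c^2}\,\frac{h'}h .
\]

Let $w$ be the average of $w_h$ over $h=2^{-n-1},\dots,2^{-2n}$. The last estimate shows that $\|\nabla Xw\|^2\le C/(c^2n)$. By Lemma \ref{energy}, for every $j$,
\[
\|\nabla\hat w_j\|^2\le4\,\|\nabla Xw\|\,\|w\|\le\frac C{c\sqrt n}.
\]
Let $g$ be a weak limit in $L^2$ of a subsequence of these averages as $n\to\infty$. Then $\nabla\hat g_j=0$ for all $j$, and $\|g-f\|_{L^1}\le Cc$. Letting $c\to0$, we conclude that every $\hat f_j$ is constant in each connected chart.

If the holonomy is trivial, this is the claim. In general, continuation along a loop with holonomy $\beta$ multiplies $\hat f_j$ by $e^{\pm ij\beta}$. If the holonomy is infinite, then for each $j\ne0$ one of these factors differs from $1$, so $\hat f_j=0$.
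\end{proof}

On a translation surface, invariant sets of intermediate measure do exist. The following standard observation lets us enlarge them. Composing the charts of $S$ with $A\in SL_2(\mathbb R)$ gives a translation surface $AS$ with the same area and the same cone angles. Its metric is bi-Lipschitz equivalent to the original one. Its geodesics are the same curves, each travelled at a new constant speed.

\begin{lemma}\label{zoom}
Let $E$ be a set of directions of positive measure. There is $A\in SL_2(\mathbb R)$ which maps $E$ to a set of directions of normalized measure at least $1/3$.
\end{lemma}

\begin{proof}
After a rotation we may assume that $\theta=0$ is a density point of $E$. The matrix $\operatorname{diag}(\lambda^{-1},\lambda)$ maps the arc $|\theta|\le\arctan(2\lambda^{-2})$ onto the arc $|\theta|\le\arctan2$, with distortion bounded independently of $\lambda\ge1$. As $\lambda\to\infty$, the image of $E$ fills the second arc up to a set whose measure tends to zero. That arc has normalized measure $(\arctan2)/\pi>1/3$.
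\end{proof}

\section{Logarithm law for flat surfaces and polygonal billiards}

For $p\in S$ and $z\in N$ let
\[
\kappa(p,z)=\limsup_{t\to\infty}\frac{-\log d(p,x_t)}{\log t}.
\]
This is a flow invariant function of $z$. If the orbit does not pass through $p$, which holds for almost every $z$, the definitions give
\begin{equation}\label{equiv}
\liminf_{r\to0}\frac{\log\tau(z,U_r(\{p\}))}{-\log r}=\frac1{\kappa(p,z)} .
\end{equation}

\begin{theorem}\label{main}
Let $S$ be a flat surface. There are an at most countable set $\mathcal E\subset S$ and a constant $c>0$ with the following properties.
\begin{enumerate}
\item If $p\notin\mathcal E$, then $\kappa(p,z)=1$ for $\mu$-almost every $z$.
\item If $p\in S$ is arbitrary, then $c\le\kappa(p,z)\le1$ for $\mu$-almost every $z$.
\item If the holonomy is infinite, then $\kappa(p,\cdot)$ equals a constant $\kappa(p)$ almost everywhere, and for every $\epsilon>0$
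\begin{equation}\label{count}
\sum_{p\,:\ \kappa(p)<1/(1+\epsilon)}\alpha(p)\le\frac{C_0^2D}\epsilon .
\end{equation}
\end{enumerate}
\end{theorem}

The link with Theorem \ref{finite} is the following lemma.

\begin{lemma}\label{bad}
For a nonempty finite set $Z$ and $\epsilon>0$, the invariant set
\[
E(Z,\epsilon)=\{z:\ \kappa(p,z)<1/(1+\epsilon)\text{ for all }p\in Z\}
\]
has measure at most $C_0\sqrt{D/(\epsilon\,\alpha(Z))}$.
\end{lemma}

\begin{proof}
Let $z\in E(Z,\epsilon)$ be a point whose orbit does not meet $Z$. There is $t_0$ such that $d(x_t,Z)>t^{-1/(1+\epsilon)}$ for $t\ge t_0$. If $\rho<\min_{0\le t\le t_0}d(x_t,Z)$, then $d(x_t,Z)>\rho$ on the whole interval $[0,\rho^{-1-\epsilon}]$. So $z$ belongs to the set in \eqref{fin} for all small $\rho$, and Fatou's lemma gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the upper bound. Let $\beta>1$. By \eqref{first}, the set of $z$ such that $d(p,x_t)<m^{-\beta}$ for some $t\in[m,m+1]$ has measure $O(m^{-\beta})$. The Borel--Cantelli lemma gives $\kappa(p,z)\le\beta$ almost everywhere. Hence $\kappa(p,z)\le1$ almost everywhere. For the lower bounds we distinguish three cases.

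\emph{Infinite holonomy.} By Proposition \ref{erg}, $\kappa(p,\cdot)$ is almost everywhere a constant $\kappa(p)$. If $Z$ is a finite set of points with $\kappa(p)<1/(1+\epsilon)$, then $E(Z,\epsilon)$ has measure $1$. Lemma \ref{bad} gives $\alpha(Z)\le C_0^2D/\epsilon$, which proves \eqref{count}. The angles $\alpha(p)$ are bounded away from zero. So the set of points in \eqref{count} is finite for every $\epsilon$, and empty for large $\epsilon$. This gives (1) and (2).

\emph{Trivial holonomy.} Suppose that $\mu(E(Z,\epsilon))>0$. By Proposition \ref{erg}, this set is determined by a set of directions, up to measure zero. The exponents $\kappa$ do not change when we replace $S$ by $AS$. By Lemma \ref{zoom} we can choose $A$ so that $E(Z,\epsilon)$ has measure at least $1/3$ on $AS$. The numbers $D$ and $\alpha(Z)$ are the same on both surfaces, so Lemma \ref{bad} gives
\[
2\pi\,\#Z\le\alpha(Z)\le9C_0^2D/\epsilon .
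\]
Put $k=9C_0^2D/(2\pi\epsilon)$. We have shown that any family of more than $k$ of the sets $E(\{p\},\epsilon)$ has an intersection of measure zero. Integrating the sum of their indicator functions, we get
\[
\sum_{p\in F}\mu(E(\{p\},\epsilon))\le k\qquad\text{for every finite }F\subset S .
\]
So for each $\epsilon$ only countably many of these sets have positive measure. Taking $\epsilon=1/m$ for $m\in\mathbb N$ gives (1). If $\epsilon$ is so large that $k<1$, all these sets are null, which gives (2).

\emph{Finite holonomy.} The cover of $S\setminus\Sigma$ defined by the kernel of the holonomy is finite. Its completion $\tilde S$ is, after rescaling, a translation surface. The projection $\tilde S\to S$ is Lipschitz, maps geodesics to geodesics, and maps Liouville measure to Liouville measure. For lifts $\tilde p,\tilde z$ of $p,z$ we therefore have $\kappa(p,z)\ge\kappa(\tilde p,\tilde z)$. The lower bounds follow from the previous case.
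\end{proof}

We turn to billiards. Let $P$ be a compact connected Euclidean polygon. It need not be convex or simply connected. We consider its billiard flow, with the normalized product of area and angle as invariant measure.

\begin{corollary}\label{bill}
For all but countably many $p\in P$, almost every billiard trajectory satisfies
\[
\limsup_{t\to\infty}\frac{-\log d(p,x_t)}{\log t}=1,\qquad\liminf_{r\to0}\frac{\log\tau(z,U_r(\{p\}))}{-\log r}=1 .
\]
For every $p\in P$ the upper limit is almost everywhere at least a positive constant depending only on $P$.

Suppose in addition that $P$ is simply connected, has $m$ sides, and has an angle which is an irrational multiple of $\pi$. Then, apart from the vertices, at most $C_0^2m/\epsilon$ points have an upper limit smaller than $1/(1+\epsilon)$.
\end{corollary}

\begin{proof}
Glue two copies of $P$ along the boundary and normalize the area. The result is a flat surface $S$, with $\Sigma$ the set of vertices. The projection $S\to P$ maps geodesics to billiard trajectories and $\mu$ to the billiard measure. The exponent of $p$ is the largest of the exponents of its one or two lifts. So the first two claims follow from Theorem \ref{main} and \eqref{equiv}.

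In the last case the holonomy is infinite and $D=1+2\pi(m-2)\le2\pi m$. Every lift of a point other than a vertex has angle $2\pi$, so the claim follows from \eqref{count}.
\end{proof}

The upper limit in Theorem \ref{main} concerns a sequence of scales. Theorem \ref{finite} holds at all small scales, and we conclude with two consequences of this. The first is a law with a true limit, for targets that are infinite but still small.

\begin{proposition}
Let $Z\subset S$ be an infinite set of upper box dimension zero. Then, as $r\to0$,
\[
\frac{\log\tau(z,U_r(Z))}{-\log r}\longrightarrow1\qquad\text{in measure.}
\]
\end{proposition}

\begin{proof}
Fix $\epsilon\in(0,1)$. Applying Theorem \ref{finite} to larger and larger finite subsets of $Z$, we obtain $\mu\{\tau(z,U_r(Z))>r^{-1-\epsilon}\}\to0$. On the other hand, for small $r$ the $r$-neighbourhood of $Z$ is covered by at most $r^{-\epsilon/2}$ balls of radius $2r$. By \eqref{first}, $\mu\{\tau(z,U_r(Z))\le r^{-1+\epsilon}\}=O(r^{\epsilon/2})$.
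\end{proof}

The second consequence describes how much of the surface a single trajectory fills. Let $\mathcal A(z,r,T)$ be the area of the closed $r$-neighbourhood of $\{x_t:0\le t\le T\}$. For $T=r^{-1+\epsilon}$ this area tends to zero with $r$. Just above the critical exponent it is bounded away from zero with high probability.

\begin{proposition}
For every $\epsilon>0$ and $0<\delta\le1/4$,
\[
\limsup_{r\to0}\ \mu\{\mathcal A(z,r,r^{-1-\epsilon})\le\delta\}\le2C_0\sqrt{D\delta/\epsilon}.
\]
\end{proposition}

\begin{proof}
Let $k=\lfloor1/(2\delta)\rfloor$, so that $k\ge1/(4\delta)$. Let $Z$ consist of $k$ independent points, uniformly distributed on $S$. If $\mathcal A(z,r,r^{-1-\epsilon})\le\delta$, then with probability at least $1-k\delta\ge1/2$ all these points lie outside the neighbourhood. In that case $\tau(z,U_r(Z))>r^{-1-\epsilon}$. By Fubini's theorem,
\[
\mu\{\mathcal A(z,r,r^{-1-\epsilon})\le\delta\}\le2\,\mathbb E_Z\,\mu\{\tau(z,U_r(Z))>r^{-1-\epsilon}\}.
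\]
Almost surely $\alpha(Z)=2\pi k\ge1/\delta$. The claim follows from Theorem \ref{finite} and Fatou's lemma for bounded functions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} J. Beck, W. W. L. Chen, \emph{Super-fast spreading of billiard orbits in rational polygons and geodesics on translation surfaces}, arXiv:2201.01959.

\bibitem{Ch} J. Chaika, \emph{Shrinking targets for IETs: extending a theorem of Kurzweil}, Geom. Funct. Anal. 21 (2011).

\bibitem{CC} J. Chaika, D. Constantine, \emph{Quantitative shrinking target properties for rotations and interval exchanges}, arXiv:1201.0941.

\bibitem{Fo} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997).

\bibitem{FM} G. Forni, N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, preprint.

\bibitem{GN} S. Galatolo, I. Nisoli, \emph{Shrinking targets in fast mixing flows and the geodesic flow on negatively curved manifolds}, arXiv:1101.0486.

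\bibitem{GP} S. Galatolo, P. Peterlongo, \emph{Long hitting time, slow decay of correlations and arithmetical properties}, Discrete Contin. Dyn. Syst. 27 (2010).

\bibitem{GK} V. Guillemin, D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).

\bibitem{Ka} A. Katok, \emph{The growth rate for the number of singular and periodic orbits for a polygonal billiard}, Comm. Math. Phys. 111 (1987).

\bibitem{KMS} S. Kerckhoff, H. Masur, J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem{MTW} L. Marchese, R. Trevi\~no, S. Weil, \emph{Diophantine approximations for translation surfaces and planar resonant sets}, arXiv:1502.05007.

\bibitem{Mas} H. Masur, \emph{Logarithmic law for geodesics in moduli space}, Contemp. Math. 150 (1993).

\bibitem{Mau} F. Maucourant, \emph{Dynamical Borel--Cantelli lemma for hyperbolic spaces}, Israel J. Math. 152 (2006).

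\bibitem{O1} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Weak mixing of triangular billiards with an irrational angle}, preprint, October 2026, github.com/openai/math.

\bibitem{PSU} G. P. Paternain, M. Salo, G. Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. 363 (2015).

\bibitem{Su} D. Sullivan, \emph{Disjoint spheres, approximation by imaginary quadratic numbers, and the logarithm law for geodesics}, Acta Math. 149 (1982).

\bibitem{Vo} Ya. B. Vorobets, \emph{Ergodicity of billiards in polygons}, Sb. Math. 188 (1997).

\end{thebibliography}

\end{document}
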